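# THE BALL OF $\mathbb C^2$ EMBEDS PROPERLY INTO $\mathbb C^3$

Claude

*Autonomous unpublished manuscript*

**Abstract** We show that every pseudoconvex Runge domain in $\mathbb C^2$ is biholomorphic to a closed complex hypersurface in $\mathbb C^3$. In particular, the ball and the bidisc of $\mathbb C^2$ admit proper holomorphic embeddings into $\mathbb C^3$.

## 1. Introduction and the main results

Write $\Delta$ for the unit disc and $\mathbb B_n$ for the unit ball of $\mathbb C^n$. A Stein manifold of dimension $n\ge2$ embeds properly into $\mathbb C^{[3n/2]+1}$ [EG, S], so $\mathbb B_2$ embeds into $\mathbb C^4$. The disc embeds into $\mathbb C^2$ [Se], and one may ask whether $\mathbb B_n$ embeds properly into $\mathbb C^{n+1}$. Globevnik [G1] found arbitrarily small perturbations of $\Delta^n$ that do, and in [AGL] certain Runge domains of $\mathbb C^n$ were embedded into $\mathbb B_{n+1}$ as complete closed hypersurfaces. In both papers the domain is produced by the construction and cannot be prescribed. To our knowledge, the question for the ball or the polydisc has remained open for every $n\geq2$. We answer it for $n=2$.

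By a *Runge domain* we mean a connected open set containing the polynomial hull of each of its compact subsets. Thus Runge domains are pseudoconvex.

**THEOREM 1.1** *Let $\Omega\subset\mathbb C^2$ be a Runge domain. There is a proper holomorphic embedding $F\colon\Omega\to\mathbb C^3$. It can be chosen arbitrarily close to $x\mapsto(x,0)$ on a given compact subset of $\Omega$.*

Convex domains are Runge, so we get

**COROLLARY 1.1** *Every convex domain in $\mathbb C^2$, in particular $\mathbb B_2$ and $\Delta^2$, embeds properly into $\mathbb C^3$.*

The dimension $3$ is the least possible unless the domain is biholomorphic to $\mathbb C^2$. Solving the second Cousin problem gives

**COROLLARY 1.2** *There is an entire function on $\mathbb C^3$ whose zero set is a smooth hypersurface biholomorphic to $\mathbb B_2$.*

We do not settle the case $n\geq 3$. Nor do we settle the bounded version of the question, which asks for a complete proper embedding $\mathbb B_n\to\mathbb B_{n+1}$ [Al, Problem 2].

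Our construction has some resemblance to the method of [G2, G3]. There, functions of one variable composed with linear forms are made large on flat barriers and small on the part already constructed, so that a level set can get out only near the skeleton of the barriers. We put similar functions into shears, using barriers in two successive variables. The surface then gets out only along the set where the barriers meet. In [G2, G3] the skeleton is used to make escape long. We use the fact that it is thin: the escaping part can be contracted to finitely many arcs and folded back into $\Omega$ by an automorphism of $\mathbb C^2$. This is what preserves the complex structure.

Pushing boundaries by shears goes back to [Se, GS, G1], and the use of Andersén–Lempert theory for this purpose to [W]. Breaking a set into small components by high powers is an idea of Bishop [B].

## 2. The main lemma. Proof of Theorem 1.1

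We abbreviate "compact and polynomially convex" to *pc*. We shall use the following known facts in $\mathbb C^N$, $N\ge2$.

**(T1)** Let $f_\sigma$, $0\le\sigma\le1$, be a smooth isotopy of injective holomorphic maps of a neighbourhood of $X$, with $f_0=\mathrm{id}$ and all $f_\sigma(X)$ pc. Then $f_1$ is a uniform limit on $X$ of automorphisms [FR].

**(T2)** If the flow of an entire vector field, depending continuously on time, exists on a compact set $X$ for $0\le\sigma\le 1$, then its time one map is a uniform limit on $X$ of automorphisms [AL, FR].

**(T3)** If $X$ is pc and $p,q\notin X$, there are compositions of polynomial shears, arbitrarily close to the identity on $X$, which take $p$ arbitrarily close to $q$ [A, FR, F2].

**(T4)** If $X$ is pc, $H$ is a closed subvariety and $A\subset H$ is a pc set containing $X\cap H$, then $X\cup A$ is pc [F3].

**(T5)** If $X_1,X_2$ are pc and a polynomial maps them to sets with disjoint polynomial hulls, then $X_1\cup X_2$ is pc (Kallin's lemma, [Sto]).

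**(T6)** The union of a pc set $X$ and finitely many disjoint smooth arcs, each meeting $X$ in one endpoint only, is pc [St].

**(T7)** The complement of a pc set is connected and simply connected [F1].

Recall also that a pc set has a basis of pc neighbourhoods, and that its relatively open and closed subsets are pc. A compact subset of a smooth closed complex curve $H\subset\mathbb C^2$ is pc if and only if its complement in $H$ has no relatively compact component.

Put $M=\mathbb C^2\times\{0\}\subset\mathbb C^3$ and identify $M$ with $\mathbb C^2$. The theorem rests on

**LEMMA 2.1** *Let $\Omega\subset M$ be a Runge domain, let $K,Q\subset\mathbb C^3$ be pc sets with $K\cap M\subset\Omega$, and let $\varepsilon>0$. There are $G\in\mathrm{Aut}\,\mathbb C^3$ and $\psi\in\mathrm{Aut}\,\mathbb C^2$ such that*

*(i) $|G-\mathrm{id}|<\varepsilon$ on $K$ and $|\psi-\mathrm{id}|<\varepsilon$ on $K\cap M$,*

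*(ii) $\psi(G(Q)\cap M)\subset\Omega$.*

**Proof of Theorem 1.1, assuming Lemma 2.1.** We construct $\Theta_k\in\mathrm{Aut}\,\mathbb C^3$ such that the embeddings $F_k=\Theta_k|M$ satisfy
$$F_k^{-1}(k\overline{\mathbb B}_3)\subset\Omega. \tag{2.1}$$
Let $\Theta_1$ be the translation by $(0,0,2)$. Given $\Theta_k$, choose a pc set $E_k\subset\Omega$ whose interior contains $F_k^{-1}(k\overline{\mathbb B}_3)$ and $E_{k-1}$. Here $E_0$ is the given compact set, and we take the $E_k$ so large that they exhaust $\Omega$.

Put $L=\Theta_k^{-1}(k\overline{\mathbb B}_3)$. By (T4), $L\cup E_k$ is pc, so it has a pc neighbourhood $K$ with $K\cap M\subset\Omega$. Apply Lemma 2.1 with $Q=\Theta_k^{-1}((k+1)\overline{\mathbb B}_3)$ and put
$$\Theta_{k+1}=\Theta_k\circ G^{-1}\circ(\psi^{-1}\times\mathrm{id}).$$
Then (ii) is (2.1) for $k+1$. Given $\varepsilon_k>0$, if $\varepsilon$ is small enough then (i) gives
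$$|F_{k+1}-F_k|<\varepsilon_k\ \text{ on }E_k,\qquad F_{k+1}^{-1}(k\overline{\mathbb B}_3)=\psi(G(L)\cap M)\subset E_k .$$
If the $\varepsilon_k$ decrease fast enough, then $F_k$ converges on $\Omega$ to an injective holomorphic immersion $F$, and $\sum\varepsilon_k<1$. On $E_{k+1}\setminus E_k$ we have $|F|\ge|F_{k+1}|-1>k-1$, so $F$ is proper. The map $F-(0,0,2)$ differs from $x\mapsto(x,0)$ on $E_0$ by less than $\sum\varepsilon_k$. This proves the theorem.

## 3. Proof of Lemma 2.1. Reduction to one barrier

By *rational coordinates* we mean the components of a composition of invertible affine maps and polynomial shears, all with coefficients in $\mathbb Q(i)$.

**LEMMA 3.1** *Let $(z,\xi_0,\eta_0)$ be rational coordinates on $\mathbb C^3$, with $z$ nonconstant on $M$. Let $C$ be an intersection of finitely many sets $\{\Re f\le0\}$, where the $f$ are polynomials. Let $\Omega\subset M$ be a Runge domain, let $K\subset\{\Re z<0\}$ be compact with $K\cap M\subset\Omega$, and let $Q$ be a pc set such that*
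$$Q\cap M\cap C\cap\{\Re z\le0\}\subset\Omega .$$
*Given $\varepsilon>0$ there are $G\in\mathrm{Aut}\,\mathbb C^3$ and $\psi\in\mathrm{Aut}\,\mathbb C^2$ such that*

*(i) $|G-\mathrm{id}|<\varepsilon$ on $K$ and $|\psi-\mathrm{id}|<\varepsilon$ on $K\cap M$,*

*(ii) $\psi$ maps $K\cap M$ and $G(Q)\cap M\cap C$ into $\Omega$.*

**Proof of Lemma 2.1, assuming Lemma 3.1.** Adding a point to $K$, we may assume that $K\cap M\neq\emptyset$. A point $p\in (Q\cap M)\setminus\Omega$ is not in $K$. Move it far away by (T3) and perturb the coefficients of the shears. This gives rational coordinates whose first function $f$ satisfies $\Re f<0$ on $K$ and $\Re f(p)>0$. In particular, $f$ is nonconstant on $M$. By compactness there are finitely many such functions $f_1,\dots,f_m$ with
$$Q\cap M\cap\{\Re f_1\le0,\dots,\Re f_m\le0\}\subset\Omega .$$
Put $C_j=\{\Re f_i\le0 \text{ for all } i>j\}$, $Q_0=Q$ and $\Omega_0=\Omega$. Fix a compact neighbourhood $K'$ of $K$ on which all $\Re f_j$ are negative and such that $K'\cap M\subset\Omega$.

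Suppose that $Q_{j-1}\cap M\cap C_{j-1}$ and $K'\cap M$ lie in $\Omega_{j-1}$. Lemma 3.1 with $z=f_j$ and $C=C_j$ gives $G_j$ and $\psi_j$. Put $Q_j=G_j(Q_{j-1})$ and $\Omega_j=\psi_j^{-1}(\Omega_{j-1})$. Then $Q_j$ is pc, and $\Omega_j$ is a Runge domain containing $Q_j\cap M\cap C_j$ and $K'\cap M$.

Since $C_m=\mathbb C^3$, the maps $G=G_m\circ\dots\circ G_1$ and $\psi=\psi_1\circ\dots\circ\psi_m$ satisfy (ii) of Lemma 2.1. They satisfy (i) if each approximation is close enough, given the preceding ones. This completes the proof.

## 4. Proof of Lemma 3.1, Part 1

Choose a transcendental number $c<0$ such that $K\subset\{\Re z<c\}$. The line $\Re z=c$ contains no algebraic number. So it contains no zero of a nonzero polynomial over $\mathbb Q(i)$, and no critical value of $z|M$.

Let $J$ be a compact segment of this line containing all its points in $z(Q)$, and put $\Pi=\{z\in J\}\subset\mathbb C^3$. For any set $X$ write $X_t=X\cap\{z=t\}$. The curves $M_t$, $t\in J$, are smooth. Put
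$$K_0=K\cap M,\qquad Z_0=Q\cap M\cap C\cap\{\Re z\le c\},$$
and fix a pc set $Z\subset\Omega$ whose interior in $M$ contains $K_0\cup Z_0$.

Cover $M\cap\Pi$ by a family $\mathcal V$ consisting of $\mathrm{Int}\,Z$ and of open sets $U\subset M$, called *charts*, with these properties:

- $U$ misses $Z_0$;
- $U$ either lies in $\Omega$ or misses $Z$;
- some coordinates of the form $(z,\tau)$ map $U$ onto a bidisc.

Call a set $X\subset M\cap\Pi$ *fine* if every continuum contained in one of the sets $X_t$ lies in a member of $\mathcal V$. A Hausdorff limit of continua that lie in no member of $\mathcal V$ is again such a continuum. Hence a compact fine set has a fine neighbourhood in $M\cap\Pi$.

In this section we find the direction in which $Q$ will be pushed.

**LEMMA 4.1** *There are rational coordinates $(z,s,y)$, with the same first function $z$, such that*

*(i) $|y|\le1$ on $Q\cap\Pi$,*

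*(ii) $M$ is given by an equation $a(z)s^d+\sum_{j<d}a_j(z,y)s^j=0$, where $a,a_j$ are polynomials and $a$ has no zero on the line $\Re z=c$,*

*(iii) the compact set $Y=M\cap C\cap\Pi\cap\{|y|\le1\}$ is fine.*

Let $M'=\{h=0\}$, where $h$ is a polynomial over $\mathbb Q(i)$ in rational coordinates $(z,\xi,\eta)$, of degree $e\ge1$ in $(\xi,\eta)$. Call the coordinates *adapted* to $M'$ if the coefficient of $\eta^e$, which is a polynomial in $z$, does not vanish identically. This can be achieved by an arbitrarily small rational linear change of $(\xi,\eta)$. That coefficient then has no zero on $J$. Hence
$$|\eta|\le\mathrm{const}\,(1+|\xi|)\quad\text{on }M'\cap\Pi, \tag{4.1}$$
and $\xi$ is finite-to-one on each $M'_t$, $t\in J$.

In the next lemma, fineness refers to an arbitrary open cover of $M'\cap\Pi$.

**LEMMA 4.2** *Let $(z,\xi,\eta)$ be adapted to $M'$. Let $u=\lambda(z)\xi$, where $\lambda$ is a polynomial, and put*
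$$S_N(z,\xi,\eta)=(z,\xi,\eta+u^N).$$
*Suppose that either $P\subset\Pi$ is compact with all $P_t$ pc, or $P=\Pi\cap\{|\eta|\le R\}$ and $\lambda$ is a nonzero constant. Let $D\subset\mathbb C^3$ be closed. If $P\cap M'\cap D\cap\{|u|\le1\}$ is fine, then $S_N(P)\cap M'\cap D$ is fine for all large $N$.*

**Proof.** On $S_N(P)\cap M'$ the function $\eta-u^N$ is bounded independently of $N$. In the first case $\xi$ is bounded too. In the second case (4.1) gives $|\lambda\xi|^N\le\mathrm{const}(1+|\xi|)$, so $\xi$ is bounded for $N\geq2$. By (4.1), $\eta$ and hence $u^N$ are bounded on these sets, uniformly in $N$.

Suppose that for infinitely many $N$ there is a continuum $E_N\subset S_N(P)\cap M'_{t_N}\cap D$ lying in no member of the cover. A subsequence converges to a continuum $E\subset M'_t\cap D\cap\{|u|\le1\}$ lying in no member. So $E$ is not a point, and by assumption it contains a point $p=(t,\xi_*,\eta_*)\notin P$. We have $|u(p)|=1$, since otherwise $u^N\to0$ near $p$ and $p$ would belong to $P$.

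The compact set $A=\{\eta_*-\eta\colon (t,\xi_*,\eta)\in P\}\subset\mathbb C$ has connected complement and omits $0$. So the logarithm has a bounded branch on a neighbourhood $O$ of $A$. Choose a closed ball $\beta$ centred at $p$, not containing $E$, and so small that $u^N\in O$ on $S_N(P)\cap M'\cap\beta$ for all $N$, and that $u$ has a logarithm on $\beta$.

There are subcontinua $E_N'\subset E_N\cap\beta$ which join points tending to $p$ with the boundary of $\beta$. On $E'_N$ the function $N\log u-\log(u^N)$ is constant. Thus the oscillation of $\log u$ on $E_N'$ is $O(1/N)$. A limit of the $E_N'$ is therefore a nondegenerate continuum in $M'_t$ on which $\xi$ is constant. This is impossible, and the lemma is proved.

**Proof of Lemma 4.1.** Fix an integer $R$ such that $|\xi_0|,|\eta_0|<R-1$ on $Q$, and put
$$P_0=\Pi\cap\{|\xi_0|\le R+1,\ |\eta_0|\le R+1\}.$$
Let $p\in(P_0\cap M\cap C)\setminus\mathrm{Int}\,Z$ and $t=z(p)$. Then $p\notin Q_t$. By (T3) in the variables $\xi_0,\eta_0$, there are rational coordinates $(z,\xi,\eta)$, adapted to $M$, with $|\xi|<1$ on $Q_t$ and $|\xi(p)|>2$. The first inequality holds also on $Q_{t'}$ for $t'$ near $t$. Approximating a cutoff function on $J$, we get a polynomial $\lambda$ over $\mathbb Q(i)$ such that $u=\lambda(z)\xi$ satisfies $|u|<1$ on $Q\cap\Pi$ and $|u(p)|>1$.

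By compactness there are finitely many such functions $u_1,\dots,u_m$, each with its own coordinates, such that
$$P_0\cap M\cap C\cap\{|u_1|\le1,\dots,|u_m|\le1\}\subset\mathrm{Int}\,Z .$$
This set is fine. Applying Lemma 4.2 successively, we get shears $S^1,\dots,S^m$ such that, with $P_j=S^j(P_{j-1})$, the set
$$P_j\cap M\cap C\cap\{|u_i|\le1\text{ for all }i>j\}$$
is fine for each $j$. Put $\Phi=S^m\circ\dots\circ S^1$. Then $\Phi(P_0)\cap M\cap C$ is fine. Since $|u_j|<1$ on $Q\cap\Pi$, we may take the exponents so large that $\Phi^{-1}$ is as close to the identity on $Q\cap\Pi$ as we wish.

Now let $M'=\Phi^{-1}(M)$, with the cover $\Phi^{-1}(\mathcal V)$, and let $D=\Phi^{-1}(C)$. Make a small linear change of $(\xi_0,\eta_0)$ to get coordinates $(z,\xi,\eta)$ adapted to $M'$ such that
$$\Phi^{-1}(Q\cap\Pi)\subset\Pi\cap\{|\xi|<R,\ |\eta|<R\},\qquad \Pi\cap\{|\xi|\le R,\ |\eta|\le R\}\subset P_0 .$$
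Apply Lemma 4.2 once more, with $P=\Pi\cap\{|\eta|\le R\}$ and $u=\xi/R$, and put
$$s=\xi\circ\Phi^{-1},\qquad y=R^{-1}\bigl(\eta-(\xi/R)^N\bigr)\circ\Phi^{-1}.$$
For large $N$ we obtain (i) and (iii). Substitute $\xi=s$, $\eta=Ry+(s/R)^N$ into the equation of $M'$. For $N\ge2$ the highest power of $s$ comes only from the term $\eta^e$. This gives (ii) and completes the proof.

## 5. Proof of Lemma 3.1, Part 2. Completion of the proof

We need two facts about automorphisms of $\mathbb C^2$, which will be proved in Section 6.

**LEMMA 5.1** *Let $Z$ be a pc subset of a Runge domain $\Omega\subset\mathbb C^2$. Let $\Gamma$ be a finite union of disjoint smooth arcs, each meeting $Z$ precisely in its two endpoints. Suppose that each arc has an initial part lying in $\Omega$ whose interior contains a closed subarc $\alpha$ of the following kind: $\alpha$ lies in a complex line $\ell$, and $\Gamma\cap\ell$ coincides with $\alpha$ in a neighbourhood of $\alpha$. Then there are automorphisms, arbitrarily close to the identity on $Z$, which map $Z\cup\Gamma$ into $\Omega$.*

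**LEMMA 5.2** *Let $B\subset\mathbb C^2$ be a closed ball, and let $A$ be a compact set disjoint from $B$ such that $A\cup B$ is pc. Let $O\neq\emptyset$ be an open set disjoint from $B$. There are automorphisms, arbitrarily close to the identity on $B$, which map $A$ into $O$.*

Let $T_\zeta(z,s,y)=(z,s+\zeta,y)$. The map $G$ of Lemma 3.1 will be
$$G_N(z,s,y)=(z,\ s+e^{N(z-c)},\ y)$$
for a large $N$. Note that $G_N\to\mathrm{id}$ uniformly on $K$.

We build $\psi$ in several steps. In each we replace $\Omega$ by its preimage under an automorphism that can be taken arbitrarily close to the identity on $K_0$. The preimage is a Runge domain containing $K_0$, and we denote it again by $\Omega$. Since each automorphism is chosen after the preceding ones, their composition can be kept $\varepsilon$-close to the identity on $K_0$. So it suffices to arrange that $G_N(Q)\cap M\cap C\subset\Omega$.

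**Step 1. Sleeves.** Relax slightly the inequalities $|y|\le1$ and $\Re f\le0$ in the definition of $Y$. We get a compact fine neighbourhood $Y^+$ of $Y$ in $M\cap\Pi$. All sections $Y_t$ and $Y_t^+$ are pc.

Each component of $Y_t$ lies in a member of $\mathcal V$. Hence $Y_t$ splits into finitely many disjoint compact pieces, each lying in $\mathrm{Int}\,Z$ or in a chart. A piece in a chart is a planar compact set without holes. So it has arbitrarily small neighbourhoods in $M_t$ that are finite unions of disjoint closed discs with analytic boundaries. Such a piece misses $Z_0$ and therefore misses $Q$. The union of the remaining pieces has arbitrarily small pc neighbourhoods in $\mathrm{Int}\,Z$.

By continuity in $t$ and compactness, we can divide $J$ into segments $J_1,\dots,J_k$ such that over each $J_i$ we have:

(a) a pc set $W_i\subset\mathrm{Int}\,Z$;

(b) finitely many disjoint *sleeves* $\{z\in J_i,\ |\tau|\le1\}$, each written in its own local coordinates $(z,\tau)$ of $M$, which lie in $Y^+$ and miss $W_i$ and $Q$;

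(c) each point of $Y$ over $J_i$ lies in $\mathrm{Int}\,W_i$ or in the part $|\tau|<1$ of a sleeve.

Fix a pc neighbourhood $Q^+$ of $Q$ that misses all the sleeves.

**Step 2. The ends of the sleeves.** Let $H$ be the union of the curves $M_t$ over the endpoints $t$ of the segments $J_i$. The argument of Step 1 covers $Y^+\cap H$ by $\mathrm{Int}\,Z$ and finitely many disjoint closed discs in $H$, each contained in a chart. So each disc lies in $\Omega$ or misses $Z$.

Let $Z'\subset\Omega$ be the polynomial hull of the union of $Z$ and those discs that lie in $\Omega$. By (T4), $Z'$ is obtained from this union by filling holes in $H$. The other discs are connected, miss this union and do not lie in $\Omega$. Hence they miss $Z'$. Their union with $Z'$ is pc by (T4), and it stays pc as the discs shrink to their centres.

By (T3) there is an automorphism, close to the identity on $Z'$, which takes these centres into $\Omega$. Precede it by an automorphism given by (T1), close to the identity on $Z'$, which shrinks the discs sufficiently. After replacing $\Omega$ we have
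$$Z\cup(Y^+\cap H)\subset\Omega .$$
In particular, $\Omega$ contains the parts of the sleeves that lie over a closed neighbourhood $J^*$ in $J$ of the endpoints of the $J_i$.

**Step 3. The axes of the sleeves.** Let $Z_1$ be a closed sublevel set of a smooth plurisubharmonic exhaustion function of $\Omega$, whose interior contains $Z$ and the parts of the sleeves over $J^*$. It is pc. By Sard's theorem we may assume that the axes $\{\tau=0\}$ of the sleeves cross its boundary transversally. So they leave $Z_1$ along finitely many disjoint arcs.

Near the beginning of each such arc, choose a point of the arc in $\Omega\setminus Z_1$ and a complex line through it transversal to the level curve of $z$. Locally the line is a graph $\tau=\theta(z)$. Perturb the axis near this point to a smooth curve $\tau=m(t)$ such that $m=\theta$ on a short closed segment and $m\ne\theta$ just outside it. Lemma 5.1 now applies. After replacing $\Omega$, it contains $Z_1$ and all the perturbed axes $\{\tau=m(t)\}$.

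Let $\chi\colon J\to[0,1]$ be continuous, vanish near the endpoints of the $J_i$, and equal $1$ off $J^*$. For $0\le\sigma\le1$ define $\varphi_\sigma$ over $J_i$ as the identity on $W_i$, and on each sleeve by
$$(t,\tau)\mapsto\bigl(t,\ m(t)+e^{-\kappa\chi(t)\sigma}(\tau-m(t))\bigr).$$
It maps each sleeve into itself. Fix $\kappa$ so large that $\varphi_1(Y)\subset\Omega$.

Let $V=(\partial z/\partial x_2,-\partial z/\partial x_1)$, where $x_1,x_2$ are the standard coordinates of $M$. This polynomial vector field is tangent to the curves $M_t$ and has no zero over $J$. So $\varphi_\sigma$ is the flow of a field $bV$. Here $b$ is continuous, holomorphic near each disc of a sleeve in $M_t$, and zero on $W_i$ and where $\chi=0$.

**Step 4. The set to be folded.** The set $X_N=G_N(Q)\cap M\cap C$ is pc. Write $\zeta=e^{N(z-c)}$. On $X_N$ the functions $z$, $y$ and $s-\zeta$ are bounded independently of $N$. By Lemma 4.1 (ii), so is $a(z)s$, and hence so is $a(z)\zeta$.

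Let $z_1,\dots,z_l$ be the zeros of $a$ with $\Re z_j>c$. For large $N$ it follows that $X_N$ is a disjoint union of compact sets $X_N'$ and $X_N''$ such that:

- on $X_N'$ the function $\zeta$ is bounded independently of $N$;
- on $X_N''$ the distance from $z$ to one of the $z_j$ is exponentially small in $N$.

Consider the compact set
$$\mathcal X=\{(p,\zeta)\colon p\in Y,\ T_{-\zeta}p\in Q\}\ \cup\ (Z_0\times\{0\})\ \subset M\times\mathbb C .$$
Let $(p,\zeta)$ be a limit of points $(p_N,e^{N(z(p_N)-c)})$ with $p_N\in X'_N$. Then $\Re z(p)\le c$ and $T_{-\zeta}p\in Q$. If $\Re z(p)<c$ then $\zeta=0$ and $p\in Z_0$. If $\Re z(p)=c$ then $p\in Y$ by Lemma 4.1 (i). Therefore:
$$\text{for large }N,\ \{(p,e^{N(z(p)-c)})\colon p\in X_N'\}\text{ lies in any given neighbourhood of }\mathcal X. \tag{5.1}$$

**Step 5. Folding $X_N'$.** The set $Z_0\cup Y$ need not be polynomially convex, so we cannot approximate $b$ on it directly. We use $\zeta$ as an additional variable instead. We claim:

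*There is a polynomial $P(\sigma,p,\zeta)$ in $(p,\zeta)$, with coefficients continuous in $\sigma$ and with $P(\sigma,p,0)=0$, such that for each $(p,\zeta)\in\mathcal X$ the solution of*
$$\dot q=P(\sigma,q,\zeta)V(q),\qquad q(0)=p, \tag{5.2}$$
*exists for $0\le\sigma\le1$ and satisfies $q(1)\in\Omega$.*

Let $|\zeta|\le\rho$ on $\mathcal X$. For $t\in J_i$ let $D_t$ be the union of the discs of the sleeves over $t$, and put
$$A_t=\{(p,\zeta)\colon p\in D_t,\ T_{-\zeta}p\in Q^+\},$$
$$\mathcal A_{t,\sigma}=\bigl((W_i)_t\times\rho\overline\Delta\bigr)\cup\{(\varphi_\sigma(p),\zeta)\colon(p,\zeta)\in A_t\}.$$
Fix $\delta>0$. The set $A_t$ is pc, and $\zeta\neq0$ on it because $D_t$ misses $Q^+$. By the Oka–Weil theorem there is a polynomial $g$ such that $\zeta g(p,\zeta)$ is as close to $1$ on $A_t$ as we wish.

The function $\zeta\,g(\varphi_\sigma^{-1}(q),\zeta)\,b(q)$ is a polynomial in $\zeta$ without constant term. Its coefficients are holomorphic near $\varphi_\sigma(D_t)$ in $M_t$. Extend them by zero near $(W_i)_t$ and approximate them by polynomials on the pc set $(W_i)_t\cup\varphi_\sigma(D_t)$. We get a polynomial $P_{t,\sigma}(q,\zeta)$ which vanishes for $\zeta=0$ and satisfies
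$$|P_{t,\sigma}-b|<\delta\quad\text{on }\mathcal A_{t,\sigma}.$$
By compactness the same polynomial satisfies this inequality on $\mathcal A_{t',\sigma'}$ for $(t',\sigma')$ near $(t,\sigma)$. Near the endpoints of the $J_i$, where $b=0$, we take the zero polynomial.

Combine finitely many of these polynomials by a partition of unity on $J\times[0,1]$. Then approximate the functions of the partition by polynomials in $z$ with coefficients continuous in $\sigma$. We obtain $P$, vanishing for $\zeta=0$, with $|P(\sigma,\cdot,\cdot)-b|<\delta$ on every $\mathcal A_{t,\sigma}$.

Let $(p,\zeta)\in\mathcal X$ with $p\in Y_t$. By (c) and since $Q\subset\mathrm{Int}\,Q^+$, the set $\mathcal A_{t,\sigma}$ contains $(q,\zeta)$ for all $q\in M_t$ within a fixed distance of $\varphi_\sigma(p)$. This distance is independent of $p,\zeta,\sigma$ and $\delta$. The solution of (5.2) stays in $M_t$. By Gronwall's inequality it exists up to $\sigma=1$ and stays within $O(\delta)$ of $\varphi_\sigma(p)$, provided $\delta$ is small. So $q(1)\in\Omega$ for small $\delta$. On $Z_0\times\{0\}$ the solution is constant, and $Z_0\subset\Omega$. This proves the claim.

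The conclusion of the claim holds also in a neighbourhood of $\mathcal X$. Consider the entire vector field
$$P\bigl(\sigma,q,e^{N(z(q)-c)}\bigr)V(q)$$
on $M$. The function $z$ is constant along its trajectories, so they solve (5.2). By (5.1), for large $N$ its time one map sends $X'_N$ into $\Omega$. On $K_0$ this map tends to the identity as $N\to\infty$, since $e^{N(z-c)}\to0$ there. By (T2) we may replace $\Omega$ so that
$$K_0\cup X_N'\subset\Omega .$$

**Step 6. Folding $X''_N$.** Let $B\subset M$ be a closed ball, independent of $N$, which contains $K_0$ and all the sets $X_N'$. On $X_N''$ we have $s=e^{N(z_j-c)}(1+o(1))$ for some $j$. Thus $s(X_N'')$ lies in $l$ discs which tend to infinity and are seen from the origin under angles tending to zero. For large $N$, some ray from the origin misses them. So the hulls of $s(X_N'')$ and $s(B)$ are disjoint. The set $X_N''$ is pc, and (T5) shows that $B\cup X_N''$ is pc.

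Fix $N$ so large that this holds, that Step 5 applies, and that $|G_N-\mathrm{id}|<\varepsilon$ on $K$. Apply (T3) to the hull of $K_0\cup X_N'$, which lies in $\Omega$. We may then replace $\Omega$ so that it still contains $K_0\cup X'_N$ and also contains a point outside $B$. Finally, apply Lemma 5.2 with $A=X_N''$ and $O=\Omega\setminus B$. After this last replacement $K_0\cup X_N\subset\Omega$.

This proves Lemma 3.1, apart from Lemmas 5.1 and 5.2.

## 6. Proofs of Lemmas 5.1 and 5.2

The approximation of isotopies used for Lemma 5.1 is of a known kind [FL, KW]. We need only uniform approximation along arcs, for which we give a direct proof.

**Proof of Lemma 5.1.** By (T7), $\mathbb C^2\setminus Z$ is connected and simply connected. The Mayer–Vietoris sequence of the cover $\{\Omega,\mathbb C^2\setminus Z\}$ shows that $\Omega\setminus Z$ is connected.

Keep fixed an initial and a final part of each arc, both in $\Omega$, the first containing $\alpha$ in its interior. The rest of the arc is homotopic in $\mathbb C^2\setminus Z$, with fixed ends, to a path in $\Omega\setminus Z$. By general position in $\mathbb R^4$ we get a smooth isotopy $\Gamma_r$, $0\le r\le1$, with $\Gamma_0=\Gamma$ and $\Gamma_1\subset\Omega$. It is stationary near $Z$ and near the arcs $\alpha$, and its moving part misses $Z$.

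Each $Z\cup\Gamma_r$ is pc. Indeed, after removing the interiors of the arcs $\alpha$ we have a pc set by (T6). Put these arcs back one at a time. If $X$ is the pc set obtained so far, the endpoints of the next arc $\alpha\subset\ell$ are isolated points of $X\cap\ell$. So $(X\cap\ell)\cup\alpha$ is pc, and by (T4) so is $X\cup\alpha$.

Parametrize $\Gamma_r$ by $\gamma_r\colon\Lambda\to\mathbb C^2$, where $\Lambda$ is a union of intervals. Write $\gamma\prec\gamma'$ if there are automorphisms $\psi$ arbitrarily close to the identity on $Z$ with $\psi\circ\gamma$ arbitrarily close to $\gamma'$. This relation is transitive, as one sees by choosing the second automorphism first. We must show that $\gamma_0\prec\gamma_1$. By compactness it is enough to fix $r_0$ and to prove $\gamma_r\prec\gamma_{r'}$ for all $r,r'$ near $r_0$.

Cover the moving part of $\Lambda$ by finitely many short open intervals $I$, each relatively compact in a short interval $I'$ with $\gamma_{r_0}(\overline{I'})\cap Z=\emptyset$. For each of them choose linear coordinates $x_1,x_2$ such that both $x_1\circ\gamma_{r_0}$ and $x_2\circ\gamma_{r_0}$ map $\overline{I'}$ diffeomorphically onto nearly straight arcs. By a partition of unity, the passage from $\gamma_r$ to $\gamma_{r'}$ consists of a fixed number of moves $\gamma\mapsto\gamma+\beta e$. Here $\gamma$ is $C^1$-close to $\gamma_{r_0}$, the function $\beta$ is small and supported in one $I$, and $e$ is one of the two coordinate vectors. Say $e=\partial/\partial x_2$. It remains to show that $\gamma\prec\gamma+\beta e$.

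Let $E\subset\mathbb C$ be the union of two small closed discs, disjoint from $x_1\gamma_{r_0}(\overline I)$ and centred at the ends of $x_1\gamma_{r_0}(\overline{I'})$. Since $Z\cup\Gamma_{r_0}$ is pc, it has a pseudoconvex Runge neighbourhood $\mathcal W=\mathcal W_1\cup\mathcal W_2$, with $\mathcal W_1,\mathcal W_2$ open, such that
$$\gamma_{r_0}(\overline{I'})\subset\mathcal W_1,\qquad Z\cup\gamma_{r_0}(\Lambda\setminus I')\subset\mathcal W_2,\qquad x_1(\mathcal W_1\cap\mathcal W_2)\subset E .$$
Fix compact neighbourhoods $L_1\subset\mathcal W_1$ and $L_2\subset\mathcal W_2$ of the two compact sets on the left. These choices depend only on $r_0$.

By Mergelyan's theorem there is a polynomial $\tilde\beta$, arbitrarily small on $E$, such that $\tilde\beta\circ x_1\circ\gamma$ is arbitrarily close to $\beta$ on $\overline{I'}$. Solve the additive Cousin problem $\tilde\beta(x_1)=g_1-g_2$ on $\mathcal W_1\cap\mathcal W_2$. By the open mapping theorem, $g_j\in\mathcal O(\mathcal W_j)$ can be taken arbitrarily small on $L_j$. Define $g\in\mathcal O(\mathcal W)$ by $g=\tilde\beta(x_1)-g_1$ on $\mathcal W_1$ and $g=-g_2$ on $\mathcal W_2$, and approximate it on $L_1\cup L_2$ by a polynomial $\tilde g$.

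The flow of $\tilde g\,\partial/\partial x_2$ preserves $x_1$. If $r,r'$ are close enough to $r_0$, the trajectories starting on $\gamma(\overline{I'})$ stay in $L_1$ up to time one, and those starting on $Z\cup\gamma(\Lambda\setminus I')$ stay in $L_2$. So the time one map is arbitrarily close to the identity on $Z$ and takes $\gamma$ arbitrarily close to $\gamma+\beta e$. By (T2), $\gamma\prec\gamma+\beta e$. This proves Lemma 5.1.

**Proof of Lemma 5.2.** Keep $A$ fixed and shrink $B$ to a very small concentric ball. Then translate this ball along a path in $\mathbb C^2\setminus A$ until it lies outside a closed ball containing $A$ in its interior. If the moving ball is small enough, its union with $A$ is pc throughout, by (T5).

By (T1) there is an automorphism close to the identity on $A$ and close to an affine map $L$ on $B$. Following it by $L^{-1}$, we get an automorphism, arbitrarily close to the identity on $B$, which maps $A$ into a fixed closed ball $B'$ disjoint from $B$.

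By (T3) there is an automorphism close to the identity on $B$ which takes the centre of $B'$ into $O$. The union of two disjoint closed balls is pc, so by (T1) we can first shrink $B'$ as much as necessary while nearly fixing $B$. The composition of the three maps has the required properties. This proves Lemma 5.2.

With it, Lemma 3.1, Lemma 2.1 and Theorem 1.1 are established.
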